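\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage{enumerate}
\usepackage[all]{xy}
\newtheorem{st}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{num}{}[section]
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\rmap}{\longrightarrow}
\newcommand{\chat}{\widehat{\mathrm{ch}}}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Vect}{Vect}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator*{\holim}{holim}

\begin{document}

\title{\v{C}ech theory for regulators of logarithmic connections}
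\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}

We study the Chern classes, in Deligne cohomology, of vector bundles with an integrable logarithmic connection. For a flat bundle on a smooth projective variety $X$, Bloch \cite{Bl} conjectured and Reznikov \cite{Re} proved that the classes $c_p$ with $p\geq 2$ are torsion. Most flat bundles in algebraic geometry, however, exist only on the complement of a normal crossings divisor $D$. If the monodromy around $D$ is unipotent, such a bundle has a canonical extension to $X$ \cite{De}, and one expects its Chern classes to be torsion as well. This problem goes back to Deligne and Esnault, and was taken up by Iyer and Simpson \cite{IS1, IS2}.

The difficulty is that the extension is not flat. There is no map from $X$ to the classifying space of a discrete linear group, and Reznikov's argument starts from such a map. Iyer and Simpson build a substitute by filtering the local system near $D$ and patching. In this way they settle the case of a smooth divisor \cite{IS2} and that of two smooth components \cite{IS3}, which are the strongest results known to us. Their method needs compatible filtrations along all intersections of components, and it needs the monodromy to be unipotent, at least after a finite cover.

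Our aim is to settle the problem for every divisor with simple normal crossings, and to remove the assumption on the monodromy. We prove that $c_p(E)$ is torsion for $p\geq 2$ whenever $1$ is not a rational linear combination of eigenvalues of the residues (Theorem \ref{main}). Canonical extensions are the case where all these eigenvalues are zero, and for them it is enough that $X$ be compact K\"ahler. After a finite cover, the theorem applies to \emph{every} local system on $X\setminus D$ (Corollary \ref{parab}).

We use a \v{C}ech complex from the work of Crainic and Moerdijk on leaf spaces \cite{CM}. They replace a space by the discrete category of its basic open sets, choose a connection on each open set without asking for any compatibility, and compute characteristic classes on strings of embeddings. We do the same with polydiscs adapted to $D$. On each polydisc the bundle has a flat connection without poles, and along a string these connections differ by commuting endomorphisms. This gives the vanishing of the rational Chern classes (Section \ref{cocycle}). In the unipotent case the differences are nilpotent, so algebraic $K$-theory does not see them. We obtain a map from the nerve of the category to the $K$-theory space of the coefficient ring (Section \ref{kclass}), and no filtration has to be chosen.

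Once this map is available we follow Reznikov's plan, which combines rigidity, harmonic metrics and Borel's theorem (Section \ref{vanishing}). The use of a map to $K$-theory, and of harmonic metrics on $X\setminus D$, is already in \cite{IS2}. That unipotent groups can be collapsed without changing $K$-theory is also the theme of \cite{CJ}. In Section \ref{arbitrary} we reduce general residues to nilpotent ones, using theorems of Simpson, Langer and Mochizuki on Higgs bundles. The last section gives the consequences for Higgs bundles and parabolic bundles. We make no claim about the stronger form of Bloch's conjecture in Chow groups.

\section{Logarithmic connections}\label{prelim}

This section fixes notation and collects standard facts. Throughout, $X$ is a connected compact complex manifold, $D$ is a union of smooth irreducible hypersurfaces $D_i$ with normal crossings, and $U=X\setminus D$.

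\begin{num}\label{basis}{\bf The adapted basis. }\rm
An open set $W\subset X$ is \emph{adapted} if it is a coordinate polydisc in which each $D_i$ meeting $W$ is a coordinate hyperplane $z_i=0$. We fix such coordinates on every adapted $W$, and write $I(W)$ for the set of those $i$ for which $D_i$ meets $W$. The group $\pi_1(W\setminus D)$ is free abelian on the meridians $\gamma_i$, $i\in I(W)$.

The adapted sets form a basis $\U$ of $X$, which we regard as a category under inclusion. They are contractible, so the classifying space $B\U$ is homotopy equivalent to $X$ (see \cite{Moe}). For a sheaf $\A$ on $X$ put
\[ \check{C}^k(\U;\A)=\prod_{W_0\subset\ldots\subset W_k}\Gamma(W_0,\A), \]
with the usual differential $\delta$. By \cite[Theorem 3]{CM}, applied to the groupoid with only identity arrows, this complex computes $H^*(X;\A)$ if $\A$ is acyclic on all $W\in\U$. Coherent sheaves have this property. Passing to resolutions, for any bounded complex of sheaves we have
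\begin{equation}\label{descent}
R\Gamma(X;\A)\simeq\holim_{W\in\U}R\Gamma(W;\A).
\end{equation}
\end{num}

\begin{num}\label{logconn}{\bf Residues. }\rm
A \emph{logarithmic connection} is a holomorphic vector bundle $E$ on $X$ with an integrable connection $\nabla:E\to E\otimes\Omega^1(\log D)$. Its residue $\Res_i$ is an endomorphism of $E|_{D_i}$ with constant eigenvalues. We write $E_{i,\lambda}\subset E|_{D_i}$ for the generalized eigenbundles. Let $\Lambda\subset\C$ be the $\Q$-vector space spanned by the eigenvalues of all the residues. We call $(E,\nabla)$ \emph{admissible} if
\[ \Lambda\cap\Q=0 . \]

Put $e(\lambda)=\exp(-2\pi\sqrt{-1}\,\lambda)$, and let $\Lambda$ be any $\Q$-subspace of $\C$ with $\Lambda\cap\Q=0$. Then $e$ is injective on $\Lambda$. By \cite[II.5]{De}, a local system $V$ on $U$ whose meridians have eigenvalues in $e(\Lambda)$ extends uniquely to a logarithmic connection whose residues have eigenvalues in $\Lambda$. The extension is an exact functor of $V$, and it commutes with restriction to open sets. For $\Lambda=0$ we call $V$ \emph{unipotent}, and its extension $\overline{V}$ is the \emph{canonical extension}.

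The extension has the following local form. On $W\setminus D$ the meridian $\gamma_i$ acts as an automorphism of $V$. Write this automorphism as $e(R_i)$, where $R_i$ has its eigenvalues in $\Lambda$. The $R_i$, $i\in I(W)$, extend to commuting horizontal endomorphisms of $E|_W$, and $R_i|_{D_i}=\Res_i$. They do not depend on the coordinates, and they are compatible with restriction to smaller adapted sets. There is a frame of $E|_W$ in which all the $R_i$ are constant and
\begin{equation}\label{normal}
\nabla=d+A_W,\qquad A_W=\sum_{i\in I(W)}R_i\,\frac{dz_i}{z_i}.
\end{equation}
\end{num}

\begin{num}\label{deligne}{\bf Deligne cohomology. }\rm
Put $\Q(p)=(2\pi\sqrt{-1})^p\Q$. On a complex manifold $Y$ consider the complex of sheaves
\[ \Q(p)_\D=[\,\Q(p)\to\OO\to\Omega^1\to\ldots\to\Omega^{p-1}\,], \]
with $\Q(p)$ in degree $0$. Its hypercohomology is denoted $H^*_\D(Y,\Q(p))$, and similarly with $\Z$ in place of $\Q$. For $p\geq 1$ there is a natural map
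\begin{equation}\label{flat}
\C/\Q(p)[-1]\rmap\Q(p)_\D .
\end{equation}
By the Poincar\'e lemma, it is a quasi-isomorphism when $p>\dim Y$.

Holomorphic bundles have Chern classes $c_p\in H^{2p}_\D(Y,\Z(p))$ and Chern character components $\ch^\D_p\in H^{2p}_\D(Y,\Q(p))$; see \cite{EV2}. We write $\ch_p$ for the image of $\ch^\D_p$ in ordinary cohomology. For compact K\"ahler $X$, two classes of $H^{2*}_\D(X,\Q(*))$ which vanish in ordinary cohomology have zero product. By Newton's identities, it follows that
\begin{equation}\label{newton}
\ch_1(E)=0 \text{ and } \ch_p^\D(E)=0 \text{ for all } p\geq2
\ \Longrightarrow\ c_p(E) \text{ is torsion for all } p\geq 2 .
\end{equation}
\end{num}

\begin{num}\label{reg}{\bf Regulators. }\rm
For an exact category $\mathcal{C}$, let $K(\mathcal{C})$ be Quillen's $K$-theory space \cite{Qu}. Every object of $\mathcal{C}$ gives a point of it. Exact functors act on these spaces, and so do contravariant ones, through the natural equivalence $K(\mathcal{C}^{op})\simeq K(\mathcal{C})$. Let $\Vect(Y)$ be the category of holomorphic vector bundles on $Y$. Let $\HH_p(Y)$ be the space associated to the complex $R\Gamma(Y;\Q(p)_\D)[2p]$, so that $\pi_j\HH_p(Y)=H^{2p-j}_\D(Y,\Q(p))$. The construction of Gillet and Beilinson \cite{Gi, Be} refines $\ch^\D_p$ to an additive morphism
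\begin{equation}\label{gillet}
\ch^\D_p:K(\Vect(Y))\rmap\HH_p(Y)
\end{equation}
of presheaves of spaces on complex manifolds. When $Y$ is a point and $p\geq1$, the target is an Eilenberg--MacLane space, and (\ref{gillet}) is a primitive class
\[ r_p\in H^{2p-1}(K(\C);\C/\Q(p)). \]
Let $b_p$ be its image with coefficients in $\C/\R(p)\cong\R$. For $p\geq2$ we need two facts.
\begin{enumerate}[(a)]
\item The class $b_p$ is a non-zero multiple of Borel's class \cite{Be, Bu}. In particular, on each discrete group $GL_N(\C)$ it is given by an invariant $(2p-1)$-form on the symmetric space $GL_N(\C)/U(N)$.
\item If $F$ is a number field, the maps $b_p\circ\sigma_*$, for all embeddings $\sigma:F\to\C$, are jointly injective on $K_{2p-1}(F)\otimes\Q$ \cite{Bo}.
\end{enumerate}
\end{num}

\section{The \v{C}ech cocycle of a logarithmic connection}\label{cocycle}

We can now state the main result.

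\begin{st}\label{main}
Let $X$ be projective and let $(E,\nabla)$ be an admissible logarithmic connection. Then
\[ c_p(E)\in H^{2p}_\D(X,\Z(p)) \]
is torsion for every $p\geq2$. If the residues are nilpotent, the same holds for every compact K\"ahler manifold $X$.
\end{st}

The nilpotent case is proved in Section \ref{vanishing}, and the general case in Section \ref{arbitrary}. Both use the following statement in ordinary cohomology. The formula in it is a version of the residue formulas of \cite{Oh} and \cite[Appendix B]{EV1}.

\begin{prop}\label{betti}
Let $X$ be K\"ahler, let $(E,\nabla)$ be admissible, and let $\iota_i:D_i\to X$ be the inclusions. For $p\geq1$ we have, in $H^{2p}(X;\C)$,
\begin{equation}\label{formula}
p\,\ch_p(E)=\pm\sum_{i,\lambda}\lambda\,(\iota_i)_*\ch_{p-1}(E_{i,\lambda}).
\end{equation}
Consequently $\ch_p(E)=0$ in $H^{2p}(X;\Q)$ for all $p\geq1$.
\end{prop}

{\it Proof:} By (\ref{normal}), $\nabla_W=\nabla-A_W$ is a holomorphic connection on $E|_W$, and the $R_i$ are horizontal for it. The differences
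\[ a(W_0,W_1)=\nabla_{W_1}-\nabla_{W_0}=A_{W_0}-A_{W_1} \]
form a cocycle in $\check{C}^1(\U;\Omega^1\otimes\mathrm{End}\,E)$, which represents the Atiyah class. Hence
\[ \tau(W_0,\ldots,W_p)=\tr\big(a(W_0,W_1)\wedge\ldots\wedge a(W_{p-1},W_p)\big) \]
represents $\pm(2\pi\sqrt{-1})^p\,p!\,\ch_p(E)$ in $H^p(X;\Omega^p)\subset H^{2p}(X;\C)$. Since $\delta A=-a$, we have $\tau=-\delta\sigma$, where
\[ \sigma(W_0,\ldots,W_{p-1})=\tr\big(A_{W_0}\wedge a(W_0,W_1)\wedge\ldots\wedge a(W_{p-2},W_{p-1})\big). \]
The cochain $\sigma$ takes its values in the middle term of the residue sequence
\[ 0\rmap\Omega^p\rmap\Omega^1(\log D)\wedge\Omega^{p-1}\rmap\bigoplus_i(\iota_i)_*\Omega^{p-1}_{D_i}\rmap0 . \]
The connecting homomorphism of this sequence is $\pm2\pi\sqrt{-1}$ times the sum of the Gysin maps. So it remains to compute the residue of $\sigma$ along $D_i$, which is the cocycle $\tr(R_i\,a^{p-1})|_{D_i}$.

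Fix a string $W_0\subset\ldots\subset W_{p-1}$ with $W_0$ meeting $D_i$. All the endomorphisms occurring in $R_i\,a^{p-1}$ belong to one commutative algebra, generated by the $R_j$ with $j\in I(W_{p-1})$. The nilpotent part of $R_i$ therefore contributes nothing to the trace. If $\Pi_{i,\lambda}$ are the spectral projections of $R_i$, we get
\[ \tr(R_i\,a^{p-1})|_{D_i}=\sum_\lambda\lambda\,\tr(\Pi_{i,\lambda}\,a^{p-1})|_{D_i}. \]
The connections $\nabla_W$ preserve the $\Pi_{i,\lambda}$, so they induce connections on $E_{i,\lambda}$. Thus $\tr(\Pi_{i,\lambda}\,a^{p-1})|_{D_i}$ represents $\pm(2\pi\sqrt{-1})^{p-1}(p-1)!\,\ch_{p-1}(E_{i,\lambda})$, with a sign which depends only on $p$. This proves (\ref{formula}).

In $H^{2p}(X;\Q)\otimes_\Q\C$, the left side of (\ref{formula}) lies in $H^{2p}(X;\Q)\otimes\Q$ and the right side lies in $H^{2p}(X;\Q)\otimes\Lambda$. These subspaces meet only in $0$. \hfill$\Box$

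\begin{num}{\bf Example. }\rm
In Theorem \ref{main}, admissibility cannot be replaced by the conclusion of Proposition \ref{betti}. Let $C$ be an elliptic curve and let $P$ be a flat line bundle on $C$ of infinite order in $\mathrm{Pic}^0(C)$. On $X=\mathbb{P}^1\times C$ take $M=\OO(1)\boxtimes P$ and $E=M\oplus M^{-1}$. This bundle has a logarithmic connection along $\{\infty\}\times C$, with residue eigenvalues $\pm1$. Its rational Chern classes vanish. But $c_2(E)=-c_1(M)^2$ is the point $P^{-2}$ of $\mathrm{Pic}^0(C)\subset H^4_\D(X,\Z(2))$, which is not torsion.
\end{num}

\section{The $K$-theory class of a unipotent local system}\label{kclass}

If the residues are nilpotent, the cocycle $\tau$ above is identically zero. So on strings in $\U$ the bundle behaves like a flat one. We now give this observation a form which makes sense over other coefficient rings. In this section $R$ is a field or a Dedekind domain, and $X$ need not be K\"ahler.

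\begin{num}{\bf The local categories. }\rm
For $W\subset X$ open, let $\LL_R(W)$ be the exact category of local systems of finitely generated projective $R$-modules on $W\setminus D$ on which all meridians act unipotently. With the restriction functors, $\LL_R$ is a presheaf of exact categories on $X$. Constant local systems define a morphism to it from the constant presheaf whose value is the category of finitely generated projective $R$-modules.
\end{num}

\begin{lem}\label{devissage}
For $W\in\U$, the map $K(R)\to K(\LL_R(W))$ is a homotopy equivalence.
\end{lem}

{\it Proof:} Let $k$ be the number of elements of $I(W)$. Let $\mathcal{M}$ be the abelian category of finitely generated $R$-modules with $k$ commuting nilpotent endomorphisms $t_1,\ldots,t_k$. Setting $t_i=\gamma_i-1$ identifies $\LL_R(W)$ with the subcategory of those objects of $\mathcal{M}$ which are projective over $R$.

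This subcategory is closed under extensions. It is also closed under subobjects, because $R$ is hereditary. Every object of $\mathcal{M}$ is a quotient of a finite sum of modules $R[t_1,\ldots,t_k]/(t_1,\ldots,t_k)^m$, and these are free over $R$. By Quillen's resolution theorem \cite[\S4]{Qu}, $K(\LL_R(W))\simeq K(\mathcal{M})$.

Let $\mathcal{M}_0\subset\mathcal{M}$ consist of the objects on which all $t_i$ vanish. The powers of the ideal $(t_1,\ldots,t_k)$ give each object of $\mathcal{M}$ a finite filtration with quotients in $\mathcal{M}_0$. By d\'evissage \cite[\S5]{Qu}, $K(\mathcal{M}_0)\simeq K(\mathcal{M})$. Finally $K(R)\simeq K(\mathcal{M}_0)$, again by the resolution theorem. All these equivalences are induced by inclusions, so the lemma follows. \hfill$\Box$

\begin{num}\label{constr}{\bf Construction of the class. }\rm
Homotopy limits preserve objectwise equivalences, and the homotopy limit of a constant diagram is a mapping space. So Lemma \ref{devissage} gives
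\[ K(\LL_R(X))\rmap\holim_{W\in\U}K(\LL_R(W))\stackrel{\simeq}{\longleftarrow}\holim_{W\in\U}K(R)=\Map(B\U,K(R)). \]
Since $B\U\simeq X$, each $V\in\LL_R(X)$ determines a homotopy class of maps
\[ \kappa(V):X\rmap K(R). \]
For $R=\C$ and $p\geq1$ we define the \emph{regulator} of $V$ by
\[ \chat_p(V)=\kappa(V)^*r_p\in H^{2p-1}(X;\C/\Q(p)). \]
When $D$ is empty, $\kappa(V)$ is the classifying map of $V$ followed by the natural map to $K(R)$.

For the statement below, fix a rank $r$ and one meridian $\gamma_i\in\pi_1(U)$ for each $D_i$. Let $\Rep$ be the scheme of representations $\rho:\pi_1(U)\to GL_r$ with $(\rho(\gamma_i)-1)^r=0$ for all $i$. It is affine and of finite type over $\Q$. We identify its points with the corresponding local systems.
\end{num}

\begin{st}\label{lift}
The classes $\kappa(V)$ and $\chat_p(V)$ have the following properties.
\begin{enumerate}[(i)]
\item If $f:R\to R'$ is a ring homomorphism, then $\kappa(V\otimes_RR')=f_*\circ\kappa(V)$.
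\item The class $\kappa(V^\vee)$ is $\kappa(V)$ followed by the duality involution of $K(R)$.
\item The map {\rm(\ref{flat})} sends $\chat_p(V)$ to $\ch^\D_p(\overline{V})$.
\item For $p\geq2$, $\chat_p$ is constant on each connected component of $\Rep(\C)$.
\end{enumerate}
\end{st}

{\it Proof:} Extension of scalars and duality are exact functors on the categories $\LL_R(W)$. They commute with restriction and with the inclusion of constant local systems. This gives (i) and (ii).

(iii) The canonical extension is an exact functor $\LL_\C(W)\to\Vect(W)$ which commutes with restriction. It sends a constant local system to the pull-back of its stalk along $W\to pt$. By the naturality of (\ref{gillet}) we get a commutative diagram of presheaves on $\U$:
\[ \xymatrix{
K(\C)\ar[d]_-{\simeq}\ar@{=}[r] & K(\Vect(pt))\ar[d]\ar[r]^-{r_p} & \HH_p(pt)\ar[d]\\
K(\LL_\C(W))\ar[r] & K(\Vect(W))\ar[r]^-{\ch^\D_p} & \HH_p(W).
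} \]
The right vertical arrow is induced by (\ref{flat}). Take homotopy limits over $\U$ and use (\ref{descent}). On $\pi_0$, the right vertical arrow becomes the map
\[ H^{2p-1}(X;\C/\Q(p))\rmap H^{2p}_\D(X,\Q(p)). \]
The point $V$ of the lower left corner goes to $\ch^\D_p(\overline{V})$ along the bottom row. By definition, it goes to $\chat_p(V)$ in the upper right corner.

(iv) Two points in one connected component of $\Rep(\C)$ can be joined by a chain of irreducible algebraic curves. After normalizing, it suffices to treat a family $V\in\LL_R(X)$, where $R$ is the coordinate ring of a smooth connected affine curve $S$. By (i), the regulator of the fibre $V_s$ is the pull-back along $\kappa(V)$ of the composite
\[ K(R)\rmap K(\Vect(S))\stackrel{\ch^\D_p}{\rmap}\HH_p(S)\rmap\HH_p(\{s\}). \]
Since $p>\dim S$, the map (\ref{flat}) is a quasi-isomorphism on $S$. Hence $\HH_p(S)\simeq\Map(S,\HH_p(pt))$, and the last arrow above is evaluation at $s$. Its homotopy class does not depend on $s$, because $S$ is connected. \hfill$\Box$

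\medskip

The proof of (iv) is Beilinson's rigidity argument \cite{Be}. Like Bott's vanishing theorem in \cite{CM}, it uses only that there are no forms of degree larger than the dimension.

\section{Vanishing of the regulators}\label{vanishing}

In this section $X$ is K\"ahler. We prove the following statement, which is stronger than the nilpotent case of Theorem \ref{main}.

\begin{st}\label{unipotent}
For every unipotent complex local system $V$ on $U$ and every $p\geq2$, we have $\chat_p(V)=0$ in $H^{2p-1}(X;\C/\Q(p))$.
\end{st}

\begin{num}\label{harmonic}{\bf Harmonic metrics. }\rm
A Hermitian metric $h$ on a flat bundle decomposes the connection as $\nabla^h+\theta+\theta^*$. Here $\nabla^h$ is unitary, $\theta$ is an endomorphism-valued $(1,0)$-form, and $\theta^*$ is its adjoint. If $h$ is pluriharmonic, then all the connections
\[ \nabla^t=\nabla^h+t\theta+\bar{t}\theta^*,\qquad |t|=1, \]
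are flat. This is Simpson's circle action \cite{Si2}.

We use the following existence theorem \cite{JZ, JYZ}: \emph{a semisimple unipotent local system on $U$ has a pluriharmonic metric of finite energy, with respect to a K\"ahler metric of Poincar\'e type along $D$.} By Fubini's theorem, for such a metric:
\begin{itemize}
\item[$(*)$] for each $i$ there is a small holomorphic disc transverse to $D_i$, centred at a smooth point of $D$, on which the restriction of $\theta$ is square integrable.
\end{itemize}
Only $(*)$ will be needed. For projective $X$ it also follows from the existence of tame, purely imaginary pluriharmonic metrics \cite{Mo3}, together with the estimate $|\theta|\leq C|dz|/(|z|\,|\log|z||)$ for nilpotent residues \cite{Si1}.
\end{num}

\begin{lem}\label{circle}
Every connected component of $\Rep(\C)$ contains a representation $\rho$ together with its conjugate dual ${}^t\bar\rho^{-1}$.
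\end{lem}

{\it Proof:} The set $\Rep(\C)$ is closed in the space of all representations, and is invariant under conjugation by the connected group $GL_r(\C)$. The semisimplification of a representation lies in the closure of its orbit. So every component contains a semisimple representation. Choose a metric $h$ for it as in \ref{harmonic}. Let $\rho_t$ be the monodromy of $\nabla^t$, in a fixed orthonormal basis at the base point. Then $\rho_t$ is continuous in $t$, and $\rho_1$ lies in the given component. The identity
\[ d\,h(u,v)=h(\nabla^1u,v)+h(u,\nabla^{-1}v) \]
shows that $\rho_{-1}={}^t\bar\rho_1^{-1}$. It remains to see that every $\rho_t(\gamma_i)$ is unipotent.

On the disc given by $(*)$, let $\ell(\epsilon)$ be the integral of $|\theta|_h$ over the circle $|z|=\epsilon$. The Cauchy--Schwarz inequality gives $\int_0\ell(\epsilon)^2\,d\epsilon/\epsilon<\infty$. Hence $\ell(\epsilon_m)\to0$ for some sequence $\epsilon_m\to0$. Let $T_{t,m}$ and $T_m$ be the holonomies of $\nabla^t$ and of $\nabla^h$ around the circle $|z|=\epsilon_m$, in an orthonormal basis. The matrix $T_m$ is unitary, and Gronwall's inequality gives
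\[ \|T_{t,m}-T_m\|\leq e^{2\ell(\epsilon_m)}-1 . \]
So the matrices $T_{t,m}$ are bounded, and $T_{t,m}-T_{1,m}\to0$ as $m\to\infty$. The difference of their characteristic polynomials therefore tends to zero. But $T_{t,m}$ is conjugate to $\rho_t(\gamma_i)$, so this difference does not depend on $m$. Thus $\rho_t(\gamma_i)$ has the same characteristic polynomial as the unipotent matrix $\rho_1(\gamma_i)$. \hfill$\Box$

\medskip

{\it Proof of Theorem \ref{unipotent}:} We first show that
\begin{equation}\label{volume}
\kappa(\rho)^*b_p=0\qquad\text{for all }\rho\in\Rep(\C).
\end{equation}
The automorphism $g\mapsto{}^t\bar{g}^{-1}$ of $GL_N(\C)$ acts on $GL_N(\C)/U(N)$ as the geodesic symmetry at the base point. It therefore multiplies every invariant form of odd degree by $-1$. By \ref{reg}(a), the involution of $K(\C)$ given by conjugation and duality sends $b_p$ to $-b_p$. Parts (i) and (ii) of Theorem \ref{lift} now give
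\[ \kappa({}^t\bar\rho^{-1})^*b_p=-\kappa(\rho)^*b_p . \]
On the other hand, $\kappa(\rho)^*b_p$ is constant on each component of $\Rep(\C)$, by Theorem \ref{lift}(iv). By Lemma \ref{circle}, this constant is equal to its own negative. Since it lies in a real vector space, (\ref{volume}) follows.

Every component of $\Rep(\C)$ contains a point with algebraic coordinates. Using Theorem \ref{lift}(iv) once more, we may assume that $V=V_0\otimes_F\C$, where $F\subset\C$ is a number field and $V_0\in\LL_F(X)$.

For a $\Q$-vector space $A$ and $m\geq1$, the primitive classes in $H^m(K(F);A)$ correspond bijectively to the homomorphisms $K_m(F)\to A$, by the Milnor--Moore theorem. Take $m=2p-1$, and pull back along $\kappa(V_0)$ the primitive class which corresponds to $K_m(F)\to K_m(F)\otimes\Q$. The result is a homomorphism
\[ k:H_{2p-1}(X;\Q)\rmap K_{2p-1}(F)\otimes\Q . \]
For each embedding $\sigma:F\to\C$, Theorem \ref{lift}(i) gives
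\begin{equation}\label{galois}
\chat_p(V_0\otimes_\sigma\C)=r_p\circ\sigma_*\circ k .
\end{equation}
The local system $V_0\otimes_\sigma\C$ is unipotent, so (\ref{volume}) applies to it. Hence $b_p\circ\sigma_*\circ k=0$ for all $\sigma$. By \ref{reg}(b) we have $k=0$, and (\ref{galois}) shows that $\chat_p(V)=0$. \hfill$\Box$

\begin{cor}\label{canonical}
If $X$ is compact K\"ahler and $V$ is unipotent, then $\ch^\D_p(\overline{V})=0$ and $c_p(\overline{V})$ is torsion, for all $p\geq2$.
\end{cor}

{\it Proof:} The first assertion follows from Theorem \ref{unipotent} and Theorem \ref{lift}(iii). The second then follows from Proposition \ref{betti} and (\ref{newton}). \hfill$\Box$

\medskip

A logarithmic connection with nilpotent residues is the canonical extension of its local system. So this proves the last sentence of Theorem \ref{main}.

\section{Arbitrary residues}\label{arbitrary}

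Now $X$ is projective, of dimension $n\geq2$; for a curve, Theorem \ref{main} is trivial. We fix an ample class $H$, and stability always means slope stability with respect to $H$, tested on invariant subsheaves. We will show that an admissible connection has the same class in $K_0(X)$ as a canonical extension.

\begin{num}\label{higgs}{\bf Logarithmic Higgs sheaves. }\rm
A \emph{logarithmic Higgs sheaf} is a coherent sheaf $G$ with an $\OO$-linear map $\theta:G\to G\otimes\Omega^1(\log D)$ such that $\theta\wedge\theta=0$. Suppose that $E$ carries a logarithmic connection or a logarithmic Higgs field, and has a finite filtration $F^\bullet$ which this operator shifts by at most one step. Then $\Gr_FE$ is a logarithmic Higgs sheaf. Because it is graded, $(\Gr_FE,\theta)\cong(\Gr_FE,t\theta)$ for all $t\in\C^*$. We use three known theorems.
\begin{enumerate}[(A)]
\item A semistable logarithmic connection or logarithmic Higgs bundle has such a filtration for which $\Gr_FE$ is torsion free and semistable. This is \cite[Theorem 5.5]{La1}, which extends Simpson's theorem for curves \cite{Si3}.
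\item Let $(G,\theta)$ be a torsion free semistable logarithmic Higgs sheaf with $\ch_1(G)H^{n-1}=\ch_2(G)H^{n-2}=0$, and with the Hilbert polynomial of a trivial bundle. Then it has a filtration whose quotients are locally free, stable logarithmic Higgs sheaves with vanishing rational Chern classes. See \cite[\S2]{La2}, from which the statement in characteristic zero follows by spreading out. The case $D=\emptyset$ goes back to \cite[Theorem 2]{Si2}.
\item Let $(G,\theta)$ be a stable logarithmic Higgs bundle with vanishing rational Chern classes, such that $(G,\theta)\cong(G,t\theta)$ for all $t\in\C^*$. Then there is a polarized complex variation of Hodge structure $V$ on $U$, with unipotent local monodromy, such that $G\cong\Gr_F\overline{V}$ for the extended Hodge filtration. This is Mochizuki's correspondence \cite[Chapters 9 and 10]{Mo2} for the trivial parabolic structure. For the extension across $D$, see also \cite{Mo1}.
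\end{enumerate}
\end{num}

\begin{prop}\label{reduction}
Let $E$ be a semistable logarithmic connection or a semistable logarithmic Higgs bundle, with $\ch_p(E)=0$ in $H^{2p}(X;\Q)$ for all $p\geq1$. Then there is a unipotent local system $V$ on $U$ with $[E]=[\overline{V}]$ in $K_0(X)$.
\end{prop}

{\it Proof:} Choose a filtration as in (A), and put $G=\Gr_FE$. Then $[G]=[E]$ in $K_0(X)$. By Riemann--Roch, $G$ has the Hilbert polynomial of a trivial bundle. So (B) gives a filtration of $G$ with locally free stable quotients $(G_j,\theta_j)$, all of slope zero.

The reflexive hulls of the Jordan--H\"older factors of a semistable Higgs sheaf are unique, up to order and isomorphism. Since $(G,\theta)\cong(G,t\theta)$, multiplication of the Higgs field by $t\in\C^*$ permutes the isomorphism classes of the $(G_j,\theta_j)$. The divisible group $\C^*$ acts trivially on any finite set. Hence (C) applies to each $G_j$, and gives a unipotent local system $V_j$ with $[G_j]=[\overline{V_j}]$. Take $V=\bigoplus V_j$. \hfill$\Box$

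\medskip

{\it Proof of Theorem \ref{main}:} Let $(E,\nabla)$ be admissible. By Proposition \ref{betti} its rational Chern classes vanish. We check that it is semistable.

Let $E'\subset E$ be a saturated subsheaf preserved by $\nabla$. It is a subbundle outside a subset of codimension two. Let $C$ be a general complete intersection curve, cut out by multiples of $H$. It avoids this subset and meets $D$ transversally at smooth points. Then $E'|_C$ has a logarithmic connection, and its residues have eigenvalues in $\Lambda$. By the residue theorem, $\deg E'|_C$ is minus the sum of the traces of these residues. So it lies in $\Lambda\cap\Z=0$. Thus $E'$ has degree zero, and $(E,\nabla)$ is semistable.

By Proposition \ref{reduction}, $E$ has the same Chern classes as a canonical extension. Corollary \ref{canonical} completes the proof. \hfill$\Box$

\section{Relations to Higgs bundles and parabolic bundles}

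We keep the assumption that $X$ is projective.

\begin{num}{\bf Higgs bundles. }\rm
Proposition \ref{reduction} puts no condition on the residues of a Higgs field. Together with Corollary \ref{canonical}, it gives the following counterpart of Theorem \ref{main}.
\end{num}

\begin{cor}
If $(E,\theta)$ is a semistable logarithmic Higgs bundle whose rational Chern classes vanish, then $c_p(E)\in H^{2p}_\D(X,\Z(p))$ is torsion for all $p\geq2$.
\end{cor}

\begin{num}{\bf Arbitrary local systems. }\rm
Let $V$ be any complex local system on $U$, and choose a decomposition of $\Q$-vector spaces $\C=\Q\oplus\Lambda$. Each eigenvalue of a meridian has the form $e(a+\lambda)$, with $a\in\Q$ and $\lambda\in\Lambda$. Let $N$ be a common denominator of the numbers $a$. By Kawamata's covering lemma \cite{Ka}, there is a finite surjection $f:Y\to X$ with the following properties: $Y$ is smooth and projective, $f^{-1}(D)$ has simple normal crossings, and all multiplicities in the divisors $f^*D_i$ are divisible by $N$.

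The meridians of $f^*V$ then have their eigenvalues in $e(\Lambda)$. By \ref{logconn}, $f^*V$ extends to an admissible logarithmic connection $E_Y$ on $Y$. Put
\[ \ch_p^{par}(V)=\frac{1}{\deg f}\,f_*\ch^\D_p(E_Y)\in H^{2p}_\D(X,\Q(p)). \]
If the local monodromy is quasi-unipotent, the choice of $\Lambda$ plays no role. In that case this class is the Chern character of the parabolic bundle attached to $V$, as in \cite{Bi, IS1}. Applying Theorem \ref{main} on $Y$, we obtain the following.
\end{num}

\begin{cor}\label{parab}
For every complex local system $V$ on $X\setminus D$, and for all choices of $\Lambda$ and $f$ as above, $\ch_p^{par}(V)=0$ for all $p\geq2$.
\end{cor}

\begin{thebibliography}{99}

\bibitem{Be} A. Beilinson, Higher regulators and values of $L$-functions, J. Soviet Math. 30 (1985), 2036--2070.

\bibitem{Bi} I. Biswas, Parabolic bundles as orbifold bundles, Duke Math. J. 88 (1997), 305--325.

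\bibitem{Bl} S. Bloch, Applications of the dilogarithm function in algebraic $K$-theory and algebraic geometry, in: Proc. Int. Symp. on Algebraic Geometry (Kyoto, 1977), 103--114.

\bibitem{Bo} A. Borel, Stable real cohomology of arithmetic groups, Ann. Sci. \'Ecole Norm. Sup. 7 (1974), 235--272.

\bibitem{Bu} J. I. Burgos Gil, The regulators of Beilinson and Borel, CRM Monograph Series 15, Amer. Math. Soc., 2002.

\bibitem{CJ} D. Clausen and M. \O rsnes Jansen, The reductive Borel--Serre compactification as a model for unstable algebraic $K$-theory, Selecta Math. 30 (2024).

\bibitem{CM} M. Crainic and I. Moerdijk, \v{C}ech--De Rham theory for leaf spaces of foliations, Math. Ann. 328 (2004), 59--85. Theorem numbers refer to the preprint of December 2000.

\bibitem{De} P. Deligne, \'Equations diff\'erentielles \`a points singuliers r\'eguliers, Lecture Notes in Math. 163, Springer, 1970.

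\bibitem{EV1} H. Esnault and E. Viehweg, Logarithmic de Rham complexes and vanishing theorems, Invent. Math. 86 (1986), 161--194.

\bibitem{EV2} H. Esnault and E. Viehweg, Deligne--Beilinson cohomology, in: Beilinson's conjectures on special values of $L$-functions, Academic Press, 1988, 43--91.

\bibitem{Gi} H. Gillet, Riemann--Roch theorems for higher algebraic $K$-theory, Adv. Math. 40 (1981), 203--289.

\bibitem{IS1} J. N. Iyer and C. Simpson, A relation between the parabolic Chern characters of the de Rham bundles, Math. Ann. 338 (2007), 347--383.

\bibitem{IS2} J. N. Iyer and C. Simpson, Regulators of canonical extensions are torsion: the smooth divisor case, arXiv:0707.0372.

\bibitem{IS3} J. N. Iyer and C. Simpson, Regulators of canonical extensions are torsion: the case of two transversally intersecting smooth divisors, preprint, 2009.

\bibitem{JYZ} J. Jost, Y.-H. Yang and K. Zuo, Harmonic metrics on unipotent bundles over quasi-compact K\"ahler manifolds, preprint, 2008.

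\bibitem{JZ} J. Jost and K. Zuo, Harmonic maps and $Sl(r,\C)$-representations of fundamental groups of quasiprojective manifolds, J. Algebraic Geom. 5 (1996), 77--106.

\bibitem{Ka} Y. Kawamata, Characterization of abelian varieties, Compositio Math. 43 (1981), 253--276.

\bibitem{La1} A. Langer, Semistable modules over Lie algebroids in positive characteristic, Doc. Math. 19 (2014), 509--540.

\bibitem{La2} A. Langer, Nearby cycles and semipositivity in positive characteristic, J. Eur. Math. Soc. 24 (2022), 3829--3872.

\bibitem{Mo1} T. Mochizuki, Asymptotic behaviour of tame nilpotent harmonic bundles with trivial parabolic structure, J. Differential Geom. 62 (2002), 351--559.

\bibitem{Mo2} T. Mochizuki, Kobayashi--Hitchin correspondence for tame harmonic bundles and an application, Ast\'erisque 309 (2006).

\bibitem{Mo3} T. Mochizuki, Asymptotic behaviour of tame harmonic bundles and an application to pure twistor $D$-modules, I, II, Mem. Amer. Math. Soc. 185 (2007).

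\bibitem{Moe} I. Moerdijk, On the weak homotopy type of \'etale groupoids, in: Integrable systems and foliations, Progr. Math. 145, Birkh\"auser, 1997.

\bibitem{Oh} M. Ohtsuki, A residue formula for Chern classes associated with logarithmic connections, Tokyo J. Math. 5 (1982), 13--21.

\bibitem{Qu} D. Quillen, Higher algebraic $K$-theory I, Lecture Notes in Math. 341, Springer, 1973, 85--147.

\bibitem{Re} A. Reznikov, All regulators of flat bundles are torsion, Ann. of Math. 141 (1995), 373--386.

\bibitem{Si1} C. Simpson, Harmonic bundles on noncompact curves, J. Amer. Math. Soc. 3 (1990), 713--770.

\bibitem{Si2} C. Simpson, Higgs bundles and local systems, Publ. Math. IH\'ES 75 (1992), 5--95.

\bibitem{Si3} C. Simpson, Iterated destabilizing modifications for vector bundles with connection, Contemp. Math. 522 (2010), 183--206.

\end{thebibliography}

\end{document}
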